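\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathscr{F}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\PP}{\mathscr{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{Thm}[Pro]{Theorem}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{MThm}{Theorem}
\newtheorem{Qu}{Question}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title{The sharp Aleksandrov maximum principle in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Aleksandrov--Bakelman--Pucci estimate, Heisenberg group, Riemannian approximation, Monge--Amp\`ere equation}

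\begin{abstract}
We determine the sharp exponent in the Aleksandrov--Bakelman--Pucci maximum principle on the Heisenberg group $H^n$. It is not the homogeneous dimension $Q=2n+2$, as had been expected, but $Q+1$. We prove the estimate in $L^{Q+1}$, in determinant form and with no assumption on the ellipticity ratio. Conversely, for each $p<Q+1$ we construct a uniformly elliptic horizontal operator for which the $L^p$ estimate fails. The proof of the estimate passes through the Riemannian metrics approximating the Carnot--Carath\'eodory metric, for each of which we establish a sharp integral inequality by means of a monotone flow.
\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of elliptic equations in nondivergence form rests on one inequality of Aleksandrov, Bakelman and Pucci. If $u$ vanishes on the boundary of a bounded domain in $\R^d$, then the maximum of $u$ is controlled by the $L^d$ norm of $\sum a_{ij}\partial_i\partial_ju/(\det a)^{1/d}$ (see \cite[Chapter 9]{GT}). No regularity of the coefficients is needed, and the same exponent $d$ serves for every ellipticity ratio. In this paper we find the corresponding inequality in the Heisenberg group.

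We first describe the setting. The group $H^n$ is $\R^{2n}\times\R$ with the product
\[(z,t)(z',t')=\left(z+z',\,t+t'+\tfrac12\, z\cdot\omega z'\right),\qquad
\omega=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.\]
The left invariant vector fields
\[X_j=\partial_{z_j}+\tfrac12\sum_i z_i\omega_{ij}\,\partial_t\quad(1\le j\le 2n),\qquad T=\partial_t\]
satisfy $[X_i,X_j]=\omega_{ij}T$. The dilations $\delta_r(z,t)=(rz,r^2t)$ multiply Lebesgue measure by $r^Q$, where $Q=2n+2$. We write $\nabla_0^2u=\frac12(X_iX_ju+X_jX_iu)_{ij}$ for the {\em horizontal Hessian} and consider the operators
\[Lu=\sum_{i,j=1}^{2n}a_{ij}X_iX_ju=\tr(a\nabla_0^2u),\]
where $a$ is a measurable field of positive definite symmetric matrices. We call $L$ {\em uniformly elliptic} if $I\le a\le\Lambda I$ for some constant $\Lambda$.

\vspace{.15in}
\noindent
{\bf Aleksandrov Problem in $H^n$: }{\em For which $p$ does every uniformly elliptic $L$ on a bounded open set $\Omega$ satisfy
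\begin{equation}\label{abp}
\sup_\Omega u\le\sup_{\partial\Omega}u+C\,\|(Lu)_-\|_{L^p(\Omega)}
\end{equation}
with $C$ independent of $u$? In particular, is this so for $p=Q$?}
\vspace{.15in}

The problem and the candidate $p=Q$ go back to Danielli, Garofalo and Nhieu, who ruled out all smaller exponents. We state their result only for $H^n$.

\begin{Thm}[\cite{DGN}] For each $1\le p<Q$ there is a uniformly elliptic $L$ for which \eqref{abp} fails.
\end{Thm}

The question has been a main motivation for the theory of horizontally convex functions (\cite{DGN2}, \cite{LMS}). Guti\'errez and Montanari \cite{GM} and Garofalo and Tournier \cite{GTo} proved maximum and comparison principles for such functions in $H^1$, in terms of $\det\nabla_0^2u+\frac34(Tu)^2$. Balogh, Calogero and Krist\'aly \cite{BCK} obtained an estimate in terms of a horizontal normal mapping. Neither quantity admits a pointwise bound by $Lu$. When $a$ is close to a multiple of the identity, one has the Cordes estimates of Domokos and Manfredi \cite{DM}. Very recently, Aleksandrov estimates were found for another class of hypoelliptic equations, the kinetic ones (\cite{HZ}, \cite{LMM}, \cite{LMMNSZ}). To our knowledge, no finite exponent was known to work for all ellipticity ratios in $H^n$, and no exponent $p\ge Q$ was known to fail.

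We solve the problem for every $n\geq1$. For a symmetric $2n\times2n$ matrix $U$, let $\D(U)=(\det U)^{1/2n}$ if $U\ge0$, and $\D(U)=0$ otherwise.

\begin{MThm}\label{I1}
Let $\Omega\subset H^n$ be a bounded open set of Carnot--Carath\'eodory diameter $d$, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$. Then
\begin{equation}\label{main}
\sup_\Omega u\le\sup_{\partial\Omega}u+C_n\,d^{\frac{Q+2}{Q+1}}\,\big\|\D(-\nabla_0^2u)\big\|_{L^{Q+1}(\Omega)},
\end{equation}
where $C_n$ depends only on $n$. Consequently, for any measurable positive definite $a$,
\begin{equation}\label{main2}
\sup_\Omega u\le\sup_{\partial\Omega}u+C_n\,d^{\frac{Q+2}{Q+1}}\,\left\|\frac{(Lu)_-}{(\det a)^{1/2n}}\right\|_{L^{Q+1}(\Omega)}.
\end{equation}
\end{MThm}

The exponent cannot be lowered, even if the constant is allowed to depend on the operator.

\begin{MThm}\label{I2}
Let $1\le p<Q+1$. There is $\Lambda=\Lambda(n,p)$ with the following property. For every nonempty bounded open $\Omega\subset H^n$ and every $\ep>0$, there are $u\in C_c^\infty(\Omega)$ and a smooth $a$ on $H^n$ with $I\le a\le\Lambda I$ such that
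\[\max u\ge1,\qquad\|(Lu)_-\|_{L^p(\Omega)}\le\ep.\]
Moreover, there is a single measurable $a$ with $I\le a\le \Lambda I$ for which \eqref{abp} fails on $\Omega$ for every $C$.
\end{MThm}

Thus \eqref{abp} holds for all uniformly elliptic operators if and only if $p\ge Q+1$. In particular the $L^Q$ estimate is false, and in $H^1$ the correct exponent is $5$.

Our approach to Theorem \ref{I1} is the one used by Pauls \cite{Pauls} for the Plateau problem. One replaces the Carnot--Carath\'eodory metric by the left invariant Riemannian metrics $g_\lambda$ in which the $X_j$ are orthonormal and $T$ is orthogonal to them with length $\lambda$. One then solves an elliptic problem for each $\lambda$ and uses the maximum principle to get bounds independent of $\lambda$. Here the elliptic problem is of Monge--Amp\`ere type, and we pose it on a compact quotient $M$ of $H^n$.

We also need a substitute for the area formula for the gradient map, which is the heart of the Euclidean proof. Extend $\omega$ by a zero row and column to a matrix of size $2n+1$. For a positive definite symmetric matrix $G$ of this size, set
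\[\Phi(G)=\int_{\{s>0\,:\;G+is\omega>0\}}s^2\det(G+is\omega)\,ds.\]
Let $\nabla^2$ denote the ordinary Hessian in the coordinates $(z,t)$, and $\langle\cdot\rangle$ the average over $M$.

\begin{MThm}\label{I3}
Let $\lambda>0$, and let $v\in C^\infty(M)$ be such that $g_\lambda+\nabla^2v>0$. Then
\[\big\langle\Phi(g_\lambda+\nabla^2v)\big\rangle\ \ge\ \Phi(g_\lambda)=c_n\lambda^2,\qquad c_n=\int_0^1s^2(1-s^2)^n\,ds.\]
\end{MThm}

The weight $s^2$ is the integrating factor in a divergence identity, Lemma \ref{div}. The measure $s^2\,ds$ raises the horizontal homogeneity of the determinant from $2n$ to $2n+3=Q+1$, and this is the source of the exponent.

Several of our tools have well known precedents. Monge--Amp\`ere equations on compact affine manifolds were studied by Cheng and Yau \cite{CY}, and Serre \cite{Serre} used the periodic Monge--Amp\`ere equation to prove determinant inequalities on tori. Proving inequalities for Hessian integrals by a flow is an idea found in \cite{Wang}. Our second derivative estimate for the flow uses a subsolution, as in \cite{Sz}. Unweighted integrals of determinants along a pencil of Hermitian forms occur in the Morse inequalities of \cite{HM}. The examples use relaxation in the sense of \cite{Dac}.

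The paper is organized as follows. Section \ref{back} collects definitions and the classical results that we quote. Section \ref{est} proves Theorem \ref{I3} and then Theorem \ref{I1}. Section \ref{egs}, which is independent of Section \ref{est}, constructs the examples of Theorem \ref{I2}. Section \ref{cons} gives some consequences and open questions.

\section{Definitions and a review of known results}\label{back}

We use the following notation throughout.
\begin{itemize}
\item $\nabla$, $\nabla^2$ and $\dv$ are the Euclidean operators in the coordinates $(z,t)$. For a matrix field, $(\dv A)_d=\sum_a\partial_aA_{da}$. For symmetric matrices, $A:B=\tr(AB)$.
\item $\theta=dt-\frac12\sum z_i\omega_{ij}\,dz_j$ is the contact form, and $g=g_\lambda=|dz|^2+\lambda^2\,\theta\otimes\theta$. Regarding $\theta$ and $T$ as column vectors, we have
\begin{equation}\label{theta}
\partial_a\theta_b=-\tfrac12\omega_{ab},\qquad\omega T=0,\qquad gT=\lambda^2\theta.
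\end{equation}
\item A {\em shear} is a linear map $P\xi=\xi+l(\xi)T$ of $\R^{2n+1}$, where $l$ is a linear form with $l(T)=0$. Shears preserve $T$, $\omega$ and volume. They act on symmetric matrices by $G\mapsto P^{\top}GP$. Left and right translations are affine maps whose linear parts are shears. The coordinate frame and the frame $X_1,\dots,X_{2n},T$ also differ by a shear. So a shear invariant function of a quadratic form, such as $\Phi$, may be evaluated in either frame.
\item The integral curves of a left invariant field $X$ are affinely parametrized lines, so $X^2v=\nabla^2v(X,X)$. In particular $\nabla_0^2v$ is the matrix $(\nabla^2v(X_i,X_j))$.
\item $\Gamma=\Z^{2n}\times\frac12\Z$, and $M=\Gamma\backslash H^n$ is the compact quotient. Functions and tensors on $M$ are identified with $\Gamma$-invariant ones on $H^n$. Since $\Gamma$ acts by volume preserving affine maps, $\nabla^2$ and $\dv$ are defined on $M$, and the divergence of a vector field on $M$ has average zero.
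\item For $v\in C^\infty(M)$ we write $G[v]=g_\lambda+\nabla^2v$. Bounds on $G[v]$ always refer to its matrix in the left invariant frame.
\end{itemize}

\subsection{Linear algebra}
Let $G>0$ be a symmetric matrix of size $2n+1$, and put $G_{TT}=G(T,T)$. Its Schur complement is the quadratic form
\[G^\flat(\xi,\xi)=\min_{c\in\R}G(\xi+cT,\xi+cT),\qquad\xi\in\R^{2n}.\]
It is shear invariant, concave and nondecreasing in $G$, and $\det G=G_{TT}\det G^\flat$. Moreover,
\begin{equation}\label{flat}
G[v]^\flat\le I+\nabla_0^2v.
\end{equation}

The Hermitian matrix $iG^{-1/2}\omega G^{-1/2}$ has eigenvalues $0$ and $\pm1/\mu_j$, where $0<\mu_1\le\dots\le\mu_n$. Hence $G+is\omega>0$ exactly when $|s|<\mu_1$, and
\begin{equation}\label{pencil}
\det(G+is\omega)=\det G\,\prod_{j=1}^n\Big(1-\frac{s^2}{\mu_j^2}\Big).
\end{equation}
The coefficient of $s^{2n}$ on the left is $(-1)^nG_{TT}$, so $\mu_1^{2n}\le\prod\mu_j^2=\det G^\flat$. Therefore
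\begin{equation}\label{upper}
\Phi(G)\le\tfrac13\mu_1^3\det G\le\tfrac13\,G_{TT}\,(\det G^\flat)^{\gamma},\qquad\gamma=\frac{2n+3}{2n}.
\end{equation}
For $G=g_\lambda$ all $\mu_j$ equal $1$ and $\det G=\lambda^2$. This gives $\Phi(g_\lambda)=c_n\lambda^2$.

\subsection{Concave equations}

\begin{Def}
Let $\U$ be an open, convex, shear invariant set of positive definite matrices. A smooth function $\F:\U\to\R$ is {\bf admissible} if it is concave and shear invariant, and its derivative $\F'$ is positive definite. If $G[v]$ takes values in $\U$, we write $\LL\psi=\F'(G[v]):\nabla^2\psi$ for the linearized operator.
\end{Def}

We quote the following consequences of classical uniformly elliptic and parabolic theory, always with $\lambda$ fixed. Parts (i) and (ii) come from the Evans--Krylov theorem, Schauder estimates and short time existence. Part (iii) comes from the parabolic Harnack inequality. See \cite[Chapter 17]{GT} and \cite[Chapters VII and XIV]{Lieb}.

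\begin{Pro}\label{std}
Let $\F$ be admissible and let $\mathscr K\subset\U$ be compact.
\begin{enumerate}
\item Let $h$ range over a bounded subset of $C^\infty(M)$. Then the smooth solutions of $\F(G[v])=v+h$ for which $G[v]$ takes values in $\mathscr K$ are bounded in $C^\infty(M)$.
\item If $v_0$ is smooth and $G[v_0]$ takes values in $\U$, then $\partial_\tau v=\F(G[v])$, $v(0)=v_0$, has a smooth solution on a maximal time interval. If $G[v]$ stays in $\mathscr K$, this interval is $[0,\infty)$, and all derivatives of $G[v]$ are bounded uniformly in time.
\item If $\psi$ solves a uniformly parabolic equation $\partial_\tau\psi=A:\nabla^2\psi$ with bounded coefficients on $M\times[0,\infty)$, then $\osc_M\psi(\cdot,\tau)\to0$ as $\tau\to\infty$.
\end{enumerate}
\end{Pro}

\section{The Maximum Principle}\label{est}

\subsection{Identities in the approximating spaces}
Fix $\lambda$ and $v\in C^\infty(M)$ with $G=G[v]>0$, and put $w=Tv$. At points where $|s|<\mu_1$, set
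\[G_s=G+is\omega,\qquad K=G_s^{-1},\qquad D=\det G_s,\qquad DK=R+iS.\]
Here $D>0$, and $DK$ is a positive definite Hermitian matrix with symmetric real part $R$ and antisymmetric imaginary part $S$. Both $R$ and $S$ are contravariant tensors on $M$. In Euclidean space, the cofactor matrix of a Hessian is divergence free. The next lemma is what remains of this fact.

\begin{Lem}\label{div}
With divergences taken at fixed $s$,
\begin{align}
\dv(s^2R)&=-\tfrac12\,\partial_s(s^2S)\,\nabla w,\label{dR}\\
\dv S&=\tfrac12\,\partial_s(R\nabla w-D\,T).\label{dS}
\end{align}
Moreover, if $R_0$ and $D_0$ denote the values at $s=0$, then
\begin{equation}\label{zero}
\big\langle R_0\nabla w\cdot\nabla w-D_0\,Tw\big\rangle=0.
\end{equation}
\end{Lem}

\begin{proof}
Differentiating the determinant and the inverse gives
\[(\dv (DK))_d=D\sum_{a,b,c}K_{dc}K_{ba}\,(\partial_cG_{ab}-\partial_aG_{cb}).\]
The third derivatives of $v$ cancel, and by \eqref{theta},
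\[\partial_cG_{ab}-\partial_aG_{cb}=\lambda^2\left(-\omega_{ca}\theta_b-\tfrac12\omega_{cb}\theta_a+\tfrac12\omega_{ab}\theta_c\right).\]
Since $K^\top=\overline K$, we obtain
\[\dv(DK)=\lambda^2D\left(-K\omega\overline K-\tfrac12K\omega K+\tfrac12\tr(K\omega)K\right)\theta.\]
Now $\overline K-K=K(G_s-\overline{G_s})\overline K=2is\,K\omega\overline K$, so $-DK\omega\overline K=S/s$ for $s\ne0$. Also $\partial_s(DK)=iD\,(\tr(K\omega)K-K\omega K)$. Hence
\[\dv(R+iS)=\lambda^2\Big(\frac Ss-\frac i2\,\partial_s(R+iS)\Big)\theta,\]
that is,
\begin{equation}\label{both}
\dv R=\lambda^2\Big(\frac Ss+\frac12\partial_sS\Big)\theta,\qquad\dv S=-\frac{\lambda^2}2\,(\partial_sR)\,\theta.
\end{equation}
By \eqref{theta}, $G_sT=\lambda^2\theta+\nabla w$. Applying $DK$ and separating real and imaginary parts, we find
\[\lambda^2R\theta=D\,T-R\nabla w,\qquad\lambda^2S\theta=-S\nabla w.\]
Substituting in \eqref{both} proves \eqref{dR} and \eqref{dS}.

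Since $S=0$ at $s=0$, letting $s\to0$ also gives $\dv R_0=-\frac32(\partial_sS)|_{s=0}\nabla w$. This is orthogonal to $\nabla w$, by antisymmetry. Further, $\partial_tG=\nabla^2w$, so $\partial_tD_0=R_0:\nabla^2w$. Therefore
\[\dv(wR_0\nabla w-wD_0T)=R_0\nabla w\cdot\nabla w-D_0\,Tw,\]
and \eqref{zero} follows.
\end{proof}

For $\ep>0$, let $\U_\ep=\{G>0:\det G>\ep\}$. By \eqref{pencil}, each $G\in\U_\ep$ determines a unique $m=m(G)\in(0,\mu_1)$ such that
\[\det(G+im\omega)=\ep.\]
At $s=m$ we have $\kappa:=-\partial_s\log D=-i\tr(K\omega)>0$. So $m$ is a smooth function of $G$, with derivative $\kappa^{-1}\operatorname{Re}K$. Since $\log\det$ is concave on positive Hermitian matrices, the set
\[\{(G,s):G+is\omega>0,\ \det(G+is\omega)\ge\ep\}\]
is convex. As $m(G)$ is the largest $s$ in the fibre over $G$, the function $m$ is concave. It follows that $-1/m$ is admissible on $\U_\ep$. Define
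\[\Phi_\ep(G)=\int_0^{m(G)}s^2\big(\det(G+is\omega)-\ep\big)\,ds,\]
and note that $\Phi_\ep$ increases to $\Phi$ as $\ep$ decreases to $0$.

\begin{Pro}\label{mono}
Let $v$ be a smooth solution on $M$ of
\begin{equation}\label{flow}
\partial_\tau v=-\frac1{m(G[v])}.
\end{equation}
Then $\langle\Phi_\ep(G[v])\rangle$ is nonincreasing in $\tau$.
\end{Pro}

\begin{proof}
At a fixed time, regard $m$ as a function on $M$ and put
\[A=\int_0^ms^2R\,ds,\qquad B=\int_0^mS\,ds,\qquad\xi=\nabla m,\qquad\eta=\tfrac12\nabla w.\]
In the rest of the proof, $R$ and $S$ are evaluated at $s=m$, where $D=\ep$. By \eqref{dR} and \eqref{dS},
\begin{align*}
\dv A&=m^2(R\xi-S\eta),\\
\dv B&=S\xi+R\eta-\tfrac12\ep T-\tfrac12(R_0\nabla w-D_0T).
\end{align*}
The integrand defining $\Phi_\ep$ vanishes at $s=m$, so $\Phi_\ep'(G)=A$. Since $\nabla\partial_\tau v=\xi/m^2$, integration by parts gives
\begin{equation}\label{e1}
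\frac d{d\tau}\langle\Phi_\ep(G)\rangle=\langle A:\nabla^2\partial_\tau v\rangle=-\langle R\xi\cdot\xi-S\eta\cdot\xi\rangle.
\end{equation}
On the other hand, $B$ is antisymmetric, so $\langle\dv B\cdot\nabla w\rangle=0$. By \eqref{zero} and $\langle Tw\rangle=0$, this says that
\begin{equation}\label{e2}
\langle S\xi\cdot\eta+R\eta\cdot\eta\rangle=0.
\end{equation}
Subtracting \eqref{e2} from \eqref{e1} completes a Hermitian square:
\[\frac d{d\tau}\langle\Phi_\ep(G)\rangle=-\big\langle(\xi-i\eta)^\top(R+iS)(\xi+i\eta)\big\rangle\le0.\qedhere\]
\end{proof}

\subsection{Convergence of the flow}
All of our second derivative estimates come from the following observation.

\begin{Lem}\label{second}
Let $\F$ be admissible and let $G=G[v]$ take values in $\U$. Then
\[X_j^2\big(\F(G)\big)\le\LL(X_j^2v)+2\lambda^2\,\F'(G):g,\qquad T^2\big(\F(G)\big)\le\LL(T^2v).\]
\end{Lem}

\begin{proof}
Let $X$ be one of $X_1,\dots,X_{2n},T$, and let $\varphi_\sigma$ be its flow, which consists of right translations. Then $\varphi_\sigma^*dz=dz$ and $\varphi_\sigma^*\theta=\theta+\sigma\alpha$, where $\alpha=\omega X$ is a constant form. We have $\alpha\otimes\alpha\le g$, and $\alpha=0$ if $X=T$. Since $\varphi_\sigma$ is affine and its linear part is a shear,
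\[\F(G)\circ\varphi_\sigma=\F\Big(|dz|^2+\lambda^2(\theta+\sigma\alpha)\otimes(\theta+\sigma\alpha)+\nabla^2(v\circ\varphi_\sigma)\Big).\]
Differentiate twice at $\sigma=0$ and discard the term containing $\F''$, which is nonpositive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{I3}]
Call the given function $v_0$. Take $\ep$ so small that $g$ and all values of $G[v_0]$ lie in $\U_\ep$. Let $\F=-1/m$, and let $v$ be the maximal solution of \eqref{flow} starting from $v_0$. In this proof, constants may depend on $n,\lambda,\ep,v_0$, but not on time.

Let $m_0=m(g)\in(0,1)$ and $\tilde v=v+\tau/m_0$. Then
\begin{equation}\label{lin}
\partial_\tau\tilde v=\F(G)-\F(g)=\Big(\int_0^1\F'(g+\sigma\nabla^2v)\,d\sigma\Big):\nabla^2\tilde v,
\end{equation}
so $|\tilde v|\le\max|v_0|$ by the maximum principle. Likewise, $\partial_\tau v=-1/m$ is annihilated by $\partial_\tau-\LL$, so $m\ge\min_Mm(G[v_0])>0$.

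We next bound $G$ from above. Evaluate $K$ at $s=m$ and put $\beta=1/(m^2\kappa)$, so that $\F'=\beta\operatorname{Re}K$. From
\[G-g=(G+im\omega)-(g+im_0\omega)-i(m-m_0)\omega\]
and $g+im_0\omega\ge(1-m_0)g$, we get
\[\LL\tilde v=\beta\tr\big(K(G-g)\big)\le\beta\big(2n+1-(1-m_0)\tr(Kg)\big)+\frac{m-m_0}{m^2}.\]
Since $\frac1{m_0}-\frac1m-\frac{m-m_0}{m^2}=\frac{(m-m_0)^2}{m_0m^2}\ge0$, it follows that
\[(\partial_\tau-\LL)\tilde v\ge\beta\big((1-m_0)\tr(Kg)-2n-1\big).\]
Let $X$ be one of $X_1,\dots,X_{2n},T$. By Lemma \ref{second}, $(\partial_\tau-\LL)X^2v\le2\lambda^2\beta\tr(Kg)$. Set $b=(2\lambda^2+1)/(1-m_0)$ and $W=X^2v-b\tilde v$. Then
\[(\partial_\tau-\LL)W\le\beta\big((2n+1)b-\tr(Kg)\big).\]
Suppose that the maximum of $W$ on $M\times[0,\tau_1]$ is attained at a positive time. At that point $\tr(Kg)\le(2n+1)b$, while $\det K=1/\ep$. So the eigenvalues of $K$ are bounded above and away from zero there, and $G=\operatorname{Re}(K^{-1})$ is bounded there. As $\tilde v$ is bounded, we conclude in all cases that $W\le C$, and hence $X^2v\le C$, everywhere.

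Thus $G$ is positive definite with bounded diagonal, and so it is bounded. Then $\mu_1$ is bounded, because $\mu_1^{2n}\le\det G^\flat$. By \eqref{pencil} and the lower bound on $m$,
\[\det G\ge\ep\,(1-m^2/\mu_1^2)^{-1}\ge(1+c)\ep\]
for some $c>0$. So $G$ stays in a compact subset of $\U_\ep$.

By Proposition \ref{std}(ii), the flow exists for all time, with uniform bounds on the derivatives of $G$. Since $\U_\ep$ is convex, \eqref{lin} is uniformly parabolic, and $\osc_M v\to0$ by Proposition \ref{std}(iii). By interpolation, $G[v]\to g$ uniformly. Proposition \ref{mono} now gives
\[\langle\Phi(G[v_0])\rangle\ge\langle\Phi_\ep(G[v_0])\rangle\ge\Phi_\ep(g).\]
Letting $\ep\to0$ finishes the proof.
\end{proof}

\subsection{Horizontal barriers from the approximating metrics}
We now let $\lambda$ become large. Two estimates will be independent of $\lambda$: the bound on $T^2v$ in the next proposition, and the bound on the oscillation in the lemma after it.

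\begin{Pro}\label{MA}
For every $\lambda>0$ and $h\in C^\infty(M)$, there is $v\in C^\infty(M)$ such that $G=G[v]>0$ and
\begin{equation}\label{MAeq}
\lambda^{-2}\,G_{TT}\,(\det G^\flat)^\gamma=e^{v+h}.
\end{equation}
Moreover, $T^2v\le\max_M|T^2h|$.
\end{Pro}

\begin{proof}
The logarithm of the left side of \eqref{MAeq} is
\[\F(G)=\log\det G+(\gamma-1)\log\det G^\flat-2\log\lambda.\]
This function is admissible on the cone of positive definite matrices. It satisfies $\F(g)=0$ and, by homogeneity, $\F'(G):G=2n+4$. We apply the continuity method to
\[\F(G[v])=v+\sigma h,\qquad0\le\sigma\le1.\]
For $\sigma=0$ we have the solution $v=0$. The linearization $\LL-1$ is invertible on H\"older spaces, so the set of $\sigma$ for which there is a smooth solution is open. To see that it is closed, it suffices by Proposition \ref{std}(i) to confine $G$ to a compact set of positive definite matrices.

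We have $G\le g$ at a maximum of $v$, and $G\ge g$ at a minimum. Hence $|v|\le\max|h|$. By Lemma \ref{second},
\[\LL(T^2v)\ge T^2v+\sigma T^2h.\]
Evaluating at a maximum of $T^2v$ gives $T^2v\le\max|T^2h|$. Next, $\LL v=2n+4-\F':g$, so the same lemma gives
\[\LL(X_j^2v-2\lambda^2v)\ge X_j^2v+\sigma X_j^2h-2\lambda^2(2n+4).\]
Evaluating at a maximum of $X_j^2v-2\lambda^2v$, and using the bound on $v$, we get $X_j^2v\le C(n,\lambda,h)$ on $M$. So $G$ is bounded above. Since $\F(G)$ is bounded below, $\det G$ is bounded away from zero, as required.
\end{proof}

\begin{Lem}\label{osc}
If $v\in C^2(M)$ and $I+\nabla_0^2v\ge0$, then $\osc v\le2d_M^2$, where $d_M$ is the Carnot--Carath\'eodory diameter of $M$.
\end{Lem}

\begin{proof}
Let $X$ be a left invariant horizontal unit field. Since $X^2v\ge-1$, Taylor's formula along its integral curves gives $\sigma Xv-\sigma^2/2\le\osc v$ for all real $\sigma$. Thus $|Xv|\le(2\osc v)^{1/2}$. Integrating along horizontal curves, we get $\osc v\le d_M(2\osc v)^{1/2}$.
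\end{proof}

\begin{Thm}\label{barrier}
There is $c=c(n)>0$ such that for every positive $f\in C^\infty(M)$ there is $v\in C^\infty(M)$ with $\osc v\le2d_M^2$ and
\[\D(I+\nabla_0^2v)\ge\frac{c\,f}{\|f\|_{L^{Q+1}(M)}}.\]
\end{Thm}

\begin{proof}
Put $h=(Q+1)\log f$ and choose $\lambda$ with $\lambda^2>\max|T^2h|$. Let $v$ be given by Proposition \ref{MA}. Then $G_{TT}=\lambda^2+T^2v\le2\lambda^2$. Since $2n\gamma=Q+1$, we obtain from \eqref{upper}, \eqref{MAeq} and \eqref{flat} that
\[3\lambda^{-2}\,\Phi(G)\ \le\ e^vf^{Q+1}\ \le\ 2\,\D(I+\nabla_0^2v)^{Q+1}.\]
By the first inequality and Theorem \ref{I3}, $e^{\max v}\langle f^{Q+1}\rangle\ge3c_n$. By Lemma \ref{osc}, it follows that
\[e^v\ge3c_n\,e^{-2d_M^2}\,\langle f^{Q+1}\rangle^{-1}\]
everywhere. The second inequality now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{I1}]
Since $\frac{Q+2}{Q+1}=2-\frac Q{Q+1}$, inequality \eqref{main} is invariant under dilations and left translations. So we may assume that $0\in\Omega$ and $d=d_0$, where $d_0=d_0(n)$ is so small that the ball of radius $2d_0$ about $0$ embeds in $M$. We may also assume that the norm $N$ on the right of \eqref{main} is finite.

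Let $\Omega'\Subset\Omega$ be open and let $\delta>0$. Since $\D(-\nabla_0^2u)$ is continuous, there is a positive $f\in C^\infty(M)$ with
\[f>\D(-\nabla_0^2u)\ \text{ on }\overline{\Omega'},\qquad\|f\|_{L^{Q+1}(M)}\le N+\delta.\]
Take $v$ from Theorem \ref{barrier}, and define a function on $H^n$ by
\[\phi=c^{-1}(N+\delta)\left(\tfrac12|z|^2+v\right).\]
Then $\D(\nabla_0^2\phi)\ge f$ and $\osc_\Omega\phi\le C(n)(N+\delta)$. At an interior maximum of $u+\phi$ in $\Omega'$, we would have $-\nabla_0^2u\ge\nabla_0^2\phi$. This would give $\D(-\nabla_0^2u)\ge f$, a contradiction. Hence
\[\sup_{\Omega'}u\le\sup_{\partial\Omega'}u+C(n)(N+\delta).\]
Letting $\delta\to0$ and exhausting $\Omega$ proves \eqref{main}. Finally, the inequality of arithmetic and geometric means gives $2n(\det a)^{1/2n}\,\D(-\nabla_0^2u)\le(Lu)_-$, and \eqref{main2} follows.
\end{proof}

\noindent{\em Remark:} Theorem \ref{I1} remains true for $u\in C(\overline\Omega)$ whose distributional derivatives $X_iX_ju$ lie in $L^{Q+1}_{loc}(\Omega)$. Indeed, mollification on the left commutes with the $X_j$, and $\D$ is continuous with linear growth. So \eqref{main} passes to the limit on each $\Omega'\Subset\Omega$.

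\section{Examples}\label{egs}

The examples of \cite{DGN} concentrate at a point. Ours concentrate along the horizontal subgroup $\R^n\times\{0\}\times\{0\}$, in a tube of width $\rho^2$ in the other $n$ horizontal directions and of height $\rho^3$. This tube has volume of order $\rho^{2n+3}=\rho^{Q+1}$. To keep the ellipticity bounded, we fix $\rho$ and repeat the construction at smaller and smaller scales, exchanging the two groups of horizontal variables each time. A relaxation argument carries out the repetition for us.

\subsection{Relaxation}
Fix $p\ge1$ and $\Lambda\ge1$. For a symmetric $2n\times2n$ matrix $U$, set
\[\PP(U)=\Big(\min_{I\le a\le\Lambda I}a:U\Big)_+=\big(\tr U_+-\Lambda\tr U_-\big)_+.\]
Let $B_1$ be the unit Carnot--Carath\'eodory ball, and define
\[\Psi(U)=\inf_{v\in C_c^\infty(B_1)}\frac1{|B_1|}\int_{B_1}\PP(U+\nabla_0^2v)^p.\]
The function $\PP$ is nondecreasing, Lipschitz and positively homogeneous of degree one. Hence so is $\Psi^{1/p}$. Also $0\le\Psi\le\PP^p$.

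\begin{Lem}\label{relax}
\begin{enumerate}
\item Let $O$ be a bounded open set, $U$ a continuous symmetric matrix field on $\overline O$, and $\delta>0$. There is $v\in C_c^\infty(O)$ with $|v|\le\delta$ and
\[\int_O\PP(U+\nabla_0^2v)^p\le\int_O\Psi(U)+\delta.\]
\item Let $U$ be a constant matrix, and let $v\in C^\infty(H^n)$ be invariant under left translation by a cocompact lattice. Then $\Psi(U)\le\langle\Psi(U+\nabla_0^2v)\rangle$, the average being taken over the quotient.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) First let $U$ be constant, and take $v_1\in C_c^\infty(B_1)$ almost attaining $\Psi(U)$. The function $\sigma^2v_1(\delta_{1/\sigma}(q^{-1}\,\cdot\,))$ gives the same average on the ball of radius $\sigma$ about $q$, and it is uniformly small when $\sigma$ is small. By Vitali's theorem, finitely many disjoint small balls fill $O$ up to a set of arbitrarily small measure. Let $v$ be the sum of the corresponding functions.

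In general, fill $O$, up to a set of small measure, by finitely many disjoint open sets on each of which $U$ is uniformly close to a constant. Apply the first case on each of them. The errors are controlled by Minkowski's inequality and the Lipschitz continuity of $\PP$ and $\Psi^{1/p}$. On the remaining set, $v=0$ and the integrand is bounded.

(ii) Applying (i) to the field $U+\nabla_0^2\psi$ shows that
\[\Psi(U)\le\frac1{|B_1|}\int_{B_1}\Psi(U+\nabla_0^2\psi)\qquad\text{for all }\psi\in C_c^\infty(B_1).\]
Take $\psi=\chi\,\sigma^2\,v\circ\delta_{1/\sigma}$, where $\chi\in C_c^\infty(B_1)$ and $0\le\chi\le1$. Then
\[\nabla_0^2\psi=\chi\,(\nabla_0^2v)\circ\delta_{1/\sigma}+O(\sigma).\]
If $F$ is continuous and periodic, then $F\circ\delta_{1/\sigma}$ tends weak-$*$ to $\langle F\rangle$ as $\sigma\to0$. Let $\sigma\to0$, and then let the measure of $B_1\setminus\{\chi=1\}$ tend to zero.
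\end{proof}

\subsection{Concentration along a horizontal subgroup}
Write $z=(x,y)\in\R^n\times\R^n$, and let $U_\rho=\diag(I_n,\rho^{-2}I_n)$.

\begin{Pro}\label{tube}
There is $C_1=C_1(n)$ such that for all small $\rho>0$ there are $v\in C^\infty(M)$ and an open set $E\subset M$ with the following properties:
\begin{enumerate}
\item $|E|\le C_1\rho^{2n+3}|M|$;
\item $I+\nabla_0^2v\le C_1U_\rho$ on $E$;
\item $I+\nabla_0^2v$ has a negative eigenvalue at each point of $M\setminus E$.
\end{enumerate}
\end{Pro}

\begin{proof}
We use the volume preserving coordinates $(x,y,r)$, where $r=\frac12x\cdot y-t$. For $1\le j\le n$ we then have
\[X_j=\partial_{x_j}+y_j\partial_r,\qquad Y_j:=X_{n+j}=\partial_{y_j}.\]
A function of $(y,r)$ with period $\frac12$ in $r$ is invariant under the normal subgroup $\Z^n\times\{0\}\times\frac12\Z$ of $\Gamma$. If it is supported in the slab $y\in(-\frac12,\frac12)^n$, it therefore extends from this slab to a $\Gamma$-invariant function.

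Fix a smooth even function $k$ on $\R$ which is constant on $[-\frac12,\frac12]$ and equals $|s|$ for $|s|\ge1$. Put $k_\ell(s)=\ell\,k(s/\ell)$ for $\ell>0$. As a function of $(s,\ell)$, it has bounded first derivatives, and its second derivatives are $O(1/\ell)$. Also $k_\ell(s)=|s|+O(\ell)$.

Let $h>0$ be small, with $1/(2\pi h)$ an integer, and let $\rho^3\le h$. Define
\[\ell(r)=\big(\rho^6+h^2\sin^2(r/h)\big)^{1/3},\qquad\sigma=(2h^2)^{1/3}.\]
Then $\ell$ has period $\frac12$, and $\rho^2\le\ell\le\sigma$. Differentiation gives $|\ell'|\le\ell^{-1/2}$ and
\[\ell''=\frac1{3\ell^2}\Big(2\cos^2\frac rh-2\sin^2\frac rh-\frac83\Big(1-\frac{\rho^6}{\ell^3}\Big)\cos^2\frac rh\Big).\]
In particular,
\begin{equation}\label{ell}
|\ell''|\le2\ell^{-2}\ \text{ everywhere},\qquad\ell''\le-\tfrac19\ell^{-2}\ \text{ where }\ell\ge2\rho^2.
\end{equation}
It follows that $|\partial_r^2\sum_jk_{\ell(r)}(y_j)|\le C_0\ell^{-2}$, where $C_0$ depends only on $n$ and $k$. Set $A=9(C_0+8)$.

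Fix $\chi\in C_c^\infty((-\frac12,\frac12)^n)$ with $\chi=1$ on $[-\frac14,\frac14]^n$. For $y\in[-\frac12,\frac12]^n$, define
\[v=\sum_{j=1}^n\big(k_\sigma(y_j)-y_j^2\big)+\chi(y)\Big[A\ell(r)+\sum_{j=1}^n\big(k_{\ell(r)}(y_j)-k_\sigma(y_j)\big)\Big].\]
The bracket is $O(\sigma)$. We now fix $h=h(n)$ so small that $\sigma<\frac14$ and the product of the bracket with each $\partial_{y_j}^2\chi$ is at most $\frac12$ in absolute value. Since $|s|-s^2=\frac14-(\frac12-|s|)^2$, the first sum extends to a smooth $\Z^n$-periodic function of $y$. The second term extends as explained above. So $v\in C^\infty(M)$. Let
\[E=\big\{\ell(r)<2\rho^2\ \text{ and }\ \tfrac12\ell(r)<|y_j|<\ell(r)\text{ for all }j\big\}.\]
On $E$ we have $|y_j|<2\rho^2$ and $h|\sin(r/h)|<3\rho^3$. This gives (i).

To prove (iii), we find a negative diagonal entry of $I+\nabla_0^2v$ at each point outside $E$. Suppose first that $|y_j|\ge\frac14$ for some $j$. Then the bracket is locally independent of $y_j$, and $Y_j^2v\le-2+\frac12<-1$. In the remaining region,
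\begin{equation}\label{inner}
v=A\ell+\sum_j\big(k_\ell(y_j)-y_j^2\big).
\end{equation}
If $|y_j|\notin(\ell/2,\ell)$ for some $j$, then $Y_j^2v=-2$. Otherwise, since we are outside $E$, we have $\ell\ge2\rho^2$. Then \eqref{ell} gives
\[X_1^2v=y_1^2\,\partial_r^2v\le y_1^2\,(C_0-A/9)\,\ell^{-2}=-8y_1^2\ell^{-2}\le-2.\]
This proves (iii).

On $E$, formula \eqref{inner} holds, $\ell$ is comparable to $\rho^2$, and $|y_j|<\ell$. Hence
\begin{gather*}
X_iX_jv=y_iy_j\,\partial_r^2v=O(1),\qquad Y_iY_jv=O(\rho^{-2}),\\
\tfrac12(X_iY_j+Y_jX_i)v=y_i\,\partial_r\partial_{y_j}v+\tfrac12\delta_{ij}\,\partial_rv=O(\rho^{-1}),
\end{gather*}
with constants depending only on $n$. This gives (ii).
\end{proof}

\subsection{Uniformly elliptic examples}

\begin{proof}[Proof of Theorem \ref{I2}]
Since $p<2n+3$, we may fix $\rho$ so small that Proposition \ref{tube} applies and
\[\vartheta:=C_1^{1+p}\rho^{2n+3-p}<1.\]
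Let $J(x,y)=(\rho^{-1/2}y,-\rho^{1/2}x)$. This map preserves $\omega$, so $\hat J(z,t)=(Jz,t)$ is a volume preserving automorphism of $H^n$. We have
\[\nabla_0^2(v\circ\hat J)=J^\top\big((\nabla_0^2v)\circ\hat J\big)J,\qquad J^\top J=\rho\,U_\rho,\qquad J^\top U_\rho J=\rho^{-1}I.\]
The values of $I+\nabla_0^2v$ on $M\setminus E$ form a compact set $\mathscr K$ of matrices, each of which has a negative eigenvalue. The same is true of $J^\top\mathscr KJ$. Fix $\Lambda=\Lambda(n,p)$ so large that $\PP$, and hence $\Psi$, vanishes on both sets.

Apply Lemma \ref{relax}(ii) to $I$ and $v$. By Proposition \ref{tube} and the monotonicity and homogeneity of $\Psi$,
\[\Psi(I)\le C_1\rho^{2n+3}\,\Psi(C_1U_\rho)=\vartheta\,\Psi(\rho U_\rho).\]
Apply it again, to $J^\top J$ and $v\circ\hat J$, with the lattice $\hat J^{-1}\Gamma$. This gives
\[\Psi(\rho U_\rho)\le C_1\rho^{2n+3}\,\Psi(C_1\rho^{-1}I)=\vartheta\,\Psi(I).\]
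Since $\Psi(I)$ is finite and $\vartheta<1$, we get $\Psi(I)=0$. By monotonicity and homogeneity, $\Psi$ vanishes identically.

Now choose $\phi_0\in C_c^\infty(\Omega)$ with $\min\phi_0=-2$, and let $0<\delta<1$. Lemma \ref{relax}(i), applied to the field $\nabla_0^2\phi_0$, yields $\phi\in C_c^\infty(\Omega)$ with
\[\min\phi\le-1,\qquad\int_\Omega\PP(\nabla_0^2\phi)^p\le\delta.\]
Near each point there is a constant matrix $a$ with $I\le a\le\Lambda I$ and
\[a:\nabla_0^2\phi\le\PP(\nabla_0^2\phi)+\delta.\]
A partition of unity gives a smooth field $a$ on $H^n$ satisfying the same inequalities. Then $u=-\phi$ has $\max u\ge1$ and $\|(Lu)_-\|_{L^p(\Omega)}\le\delta^{1/p}+\delta|\Omega|^{1/p}$. This proves the first assertion.

For the second, choose disjoint balls $\Omega_j\subset\Omega$, $j\ge1$, and apply the first assertion in $\Omega_j$ with $\ep=1/j$. Let $a$ be the resulting field on each $\Omega_j$, and let $a=I$ elsewhere.
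\end{proof}

\section{Consequences and Discussion}\label{cons}

\subsection{The Dirichlet problem}
The $L^Q$ estimate is often formulated for solutions of the Dirichlet problem, with the norm of $Lu$ in place of that of $(Lu)_-$. This weaker statement fails as well.

\begin{Pro}
Let $1\le p<Q+1$, let $\Lambda$ be as in Theorem \ref{I2}, and let $\Omega=\{|z|^2+t^2<1\}$. For each $\ep>0$ there are a smooth $a$ with $I\le a\le\Lambda I$ and a function $u\in C^\infty(\Omega)\cap C(\overline\Omega)$ such that $u=0$ on $\partial\Omega$, $\max u\ge1$ and $\|Lu\|_{L^p(\Omega)}\le2\ep$.
\end{Pro}

\begin{proof}
Let $a$ and $u_0$ be given by Theorem \ref{I2}. Choose $f\in C^\infty(\overline\Omega)$ with $f\ge(Lu_0)_-$ and $\|f\|_{L^p}\le2\ep$. Solve the elliptic problems
\[(L+\lambda^{-2}T^2)u_\lambda=-f\ \text{ in }\Omega,\qquad u_\lambda=0\ \text{ on }\partial\Omega.\]
The maximum principle gives $0\le u_\lambda\le(\max f)(1-|z|^2-t^2)$ for all $\lambda$. A weak-$*$ limit $u$ as $\lambda\to\infty$ obeys the same bounds and solves $Lu=-f$ in the sense of distributions. It is smooth in $\Omega$ by H\"ormander's hypoellipticity theorem \cite{Hor}. Finally $L(u_0-u)\ge0$, so $u\ge u_0$ by \eqref{main2}.
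\end{proof}

\subsection{The limit of the Riemannian inequalities}
Suppose that $v\in C^\infty(M)$ and $I+\nabla_0^2v>0$. Then $G=g_\lambda+\nabla^2v>0$ for large $\lambda$. As $\lambda\to\infty$, we have $\lambda^{-2}G_{TT}\to1$ and $G^\flat\to I+\nabla_0^2v$ uniformly. When $n=1$, formula \eqref{pencil} gives $\Phi(G)=c_1G_{TT}(\det G^\flat)^{5/2}$. So in $H^1$ the limit of Theorem \ref{I3} takes the simple form
\[\big\langle\det(I+\nabla_0^2v)^{5/2}\big\rangle\ge1.\]
This is the counterpart of the identity $\langle\det(I+\nabla^2v)\rangle=1$ on a flat torus.

\subsection{Further questions}
The ratio $\Lambda(n,p)$ produced in Section \ref{egs} is not explicit, and our argument gives no bound for it as $p$ approaches $Q+1$.

\begin{Qu}
For a given $\Lambda$, what is the infimum of the exponents $p$ for which \eqref{abp} holds whenever $I\le a\le\Lambda I$?
\end{Qu}

Lemma \ref{div} uses both the affine structure of a group of step two and the fact that the center is one dimensional. Our results show that the sharp exponent is not determined by the homogeneous dimension alone.

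\begin{Qu}
Does every Carnot group admit a finite exponent for which \eqref{abp} holds at all ellipticity ratios? If so, how is the least such exponent determined by the Lie algebra?
\end{Qu}

\end{document}
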